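\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\adj}{adj}
\newcommand{\RHom}{\mathbf R\!\Hom}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\REnd}{\mathbf R\mathcal End}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\VV}{\mathcal V}
\newcommand{\KK}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\ms}{\mathfrak M}
\newcommand{\alb}{\mathsf a}
\newcommand{\D}{\mathsf D}

\begin{document}
\title[Strange duality for arbitrary Mukai vectors]{Strange duality for abelian surfaces and arbitrary Mukai vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strange duality on every complex abelian surface, for every pair of orthogonal Mukai vectors of positive square, with respect to the Bridgeland stability condition determined by the pair. The vectors need not be primitive, so the moduli spaces may be singular. All three versions of the duality are obtained. For Gieseker semistable sheaves, it follows that the generic duality theorem of Bolognese, Marian, Oprea and Yoshioka holds on every polarized abelian surface, and extends to higher degrees and to nonprimitive vectors. The Verlinde numbers of the singular moduli spaces are computed as well.
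\end{abstract}
\maketitle

\section{Introduction}

Let $(X,H)$ be a polarized complex abelian surface, and let $\Lambda\subset H^{2\star}(X,\mathbb Z)$ be the lattice of algebraic classes, with the Mukai pairing
$$\langle v,w\rangle=\int_X v_2w_2-v_0w_4-v_4w_0.$$
We write $v^2=\langle v,v\rangle=2d_v$ and $v^\vee=(v_0,-v_2,v_4)$. Let $\mathsf M_v$ be the moduli space of Gieseker $H$-semistable sheaves with Mukai vector $v$. A reference sheaf $E_0$ determines a morphism
$$\alb:\mathsf M_v\to G=X\times\widehat X,\qquad \alb(E)=(\det\widehat E\otimes\det\widehat E_0^{\,-1},\ \det E\otimes\det E_0^{-1}),$$
where $\widehat E$ is the Fourier-Mukai transform. Three subspaces arise:
$$\mathsf K_v=\alb^{-1}(0),\qquad \mathsf M_v^+=\alb^{-1}(X\times 0),\qquad \mathsf M_v^-=\alb^{-1}(0\times\widehat X).$$
When $\chi(v\cdot w)=0$ and $c_1(v\cdot w)\cdot H>0$, the locus
\begin{equation}\label{bn}
\{(E,F):\mathbb H^0(E\otimes^{\mathbf L}F)\neq0\}\subset \mathsf M_v\times\mathsf M_w
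\end{equation}
gives rise to the strange duality maps
$$\D:H^0(\mathsf K_v,\Theta_w)^\vee\to H^0(\mathsf M_w,\Theta_v),\qquad
\D^\pm:H^0(\mathsf M^\pm_v,\Theta_w)^\vee\to H^0(\mathsf M^\pm_w,\Theta_v).$$

Following Le Potier, Marian and Oprea \cite{MO1} conjectured that for primitive vectors and generic $H$ these maps are isomorphisms or zero. They established many cases of $\D^\pm$ on products of elliptic curves \cite{MO2}. The map $\D$ was studied by Bolognese, Marian, Oprea and Yoshioka \cite{BMOY}. They proved that it is an isomorphism in rank one, and deduced their main theorem: $\D$ is an isomorphism for {\it generic} $(X,H)$, provided both vectors have rank at least $2$, negative Euler characteristic, and first Chern class equal to the primitive class $H$.

These arguments reduce to Hilbert schemes by Fourier-Mukai transforms and deformation. Both operations preserve the divisibility of a Mukai vector. They therefore do not reach the pairs $(mv,nw)$, which are the counterpart of arbitrary rank and level on curves. Here we treat all pairs of positive square.

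\vskip.1in
The result is simplest for complexes. Since $\RG(E\otimes^{\mathbf L}F)=\RHom(E^\vee,F)$, we replace $v$ by $v^\vee$ and consider $v,w\in\Lambda$ with
\begin{equation}\label{pair}
\langle v,w\rangle=0,\qquad v^2>0,\qquad w^2>0.
\end{equation}
For exactly one choice of the sign of $w$, which we make, the function
$$Z=\langle v,\cdot\rangle+i\langle w,\cdot\rangle$$
is the central charge of a stability condition $\sigma$ in Bridgeland's distinguished component. Let $M_v$ and $M_w$ be the moduli spaces of $\sigma$-semistable objects of classes $v$, $w$ and phases $0$, $\frac12$. Define $K_v$ and $M_v^\pm$ as above. We will see that the theta bundles on both spaces are ample.

\begin{theorem}\label{main}
Let $X$ be any abelian surface, and let $v,w$ be any vectors satisfying \eqref{pair}, primitive or not. The locus $\{(E,F):\Hom(E,F)\neq0\}\subset M_v\times M_w$ is a divisor, and induces isomorphisms
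$$\D:H^0(K_v,\Theta_w)^\vee\to H^0(M_w,\Theta_v),\qquad
\D^\pm:H^0(M^\pm_v,\Theta_w)^\vee\to H^0(M^\pm_w,\Theta_v).$$
\end{theorem}

The theorem passes to Gieseker stability unless one of certain explicit walls lies in between; see Proposition \ref{compare}. We make no claim about Gieseker moduli spaces when such a wall intervenes. Two broad cases are the following.

\begin{theorem}\label{gieseker}
Let $(X,H)$ be any polarized abelian surface, and let $v,w$ be Mukai vectors, primitive or not, with $\chi(v\cdot w)=0$. Assume one of the following.
\begin{itemize}
\item[(i)] $v=(r,dH,\chi)$ and $w=(r',d'H,\chi')$, with $r,r'\geq2$, $d,d'>0$ and $\chi,\chi'<0$. If $X$ contains an elliptic curve of $H$-degree one and $(d,\chi)=(1,-1)$, we also require $d'\leq-\chi'$, and likewise with $v,w$ exchanged.
\item[(ii)] $v,w$ have positive rank and positive square, each is divisible by some integer $\geq3$, the polarization $H$ is generic, and $c_1(v\cdot w)\cdot H>0$.
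\end{itemize}
Then \eqref{bn} defines a divisor, and $\D,\D^+,\D^-$ are isomorphisms for the Gieseker moduli spaces.
\end{theorem}

The extra requirement in (i) is automatic for $d=d'=1$. Thus the main theorem of \cite{BMOY} holds on every polarized abelian surface.

The dimensions of the spaces of sections come out of the duality.

\begin{theorem}\label{verlinde}
For all $v,w$ satisfying \eqref{pair},
$$h^0(K_v,\Theta_w)=h^0(M_w,\Theta_v)=\frac{d_v^2}{d_v+d_w}\binom{d_v+d_w}{d_v}.$$
\end{theorem}

For primitive vectors the formula goes back to \cite{MO1} and \cite{BMOY}, and we use that case. Onorati and R\'ios Ortiz \cite{OR} found the Riemann-Roch polynomial of the singular moduli spaces on $K3$ surfaces by a different method.

\vskip.1in
To prove Theorem \ref{main}, we construct an inverse. A general point $(E,F)$ of the theta divisor determines a nonsplit extension $E\to V\to F$, and $V$ turns out to be stable. The theta divisor is therefore birationally fibered over $M_{v+w}$, the fibers being one dimensional Quot schemes. Section \ref{curves} shows that this fibration is proper in codimension one. In Section \ref{inverse}, integration along the fibers attaches to two sections of the theta bundles a regular function on $K_{v+w}$, that is, a number. A residue calculation on one well-chosen fiber evaluates it. Section \ref{bundles} completes the proof, and Section \ref{sheaves} returns to sheaves.

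Finite Quot schemes underlie the proof of strange duality on curves in \cite{MO3}, following the enumerative approach of Belkale \cite{Be}; they were used on del Pezzo surfaces in \cite{BGJ}. Our lattice estimates are modeled on the wall-crossing estimates of \cite{MYY2} and \cite{BMOY}. The formulation of the duality through Fourier-Mukai transforms of Verlinde bundles is due to Popa \cite{Po} for curves and to Oprea \cite{O} for abelian surfaces.

\section{Moduli spaces and theta bundles}

\subsection{Notation and preliminaries}
We abbreviate $a=d_v$ and $b=d_w$. The lattice $\Lambda$ is even, of signature $(2,\rho(X))$. By \cite[Theorem 15.2]{Br}, the distinguished component of the space of stability conditions is the universal cover of a domain $\mathcal D$, with deck group generated by $[2]$. Here $\mathcal D$ is one of the two components of the set of $\zeta\in\Lambda_{\mathbb C}$ whose real and imaginary parts span a positive plane, and $Z=\langle\zeta,\cdot\rangle$. These stability conditions are permuted by Fourier-Mukai equivalences and by derived duality. Stable objects have classes of nonnegative square. For every stability condition, those of square zero are the shifts of simple semihomogeneous sheaves.

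We write $\mathcal S(I)$ for the objects with Harder-Narasimhan phases in $I$. The {\it stable factors} of an object are the Jordan-H\"older factors of its Harder-Narasimhan factors, listed with repetition.

For $v^2>0$, the set
$$\mathcal C_v=\{\xi\in v^\perp_{\mathbb R}:v+i\xi\in\mathcal D\}$$
is one half of the positive cone of the hyperbolic lattice $v^\perp$. Lift it to a family of stability conditions $\sigma_\xi$, and let $\ms_v(\xi)$ be the stack of $\sigma_\xi$-semistable objects of class $v$ and phase $0$. Up to shift, every Bridgeland moduli stack of class $v$ has this form, cf. \cite{Y2}: rotate until $v$ has phase $0$, and then deform $\operatorname{Re}Z$, which does not change $\mathcal S(0)$. This includes the Gieseker stacks, which occur at large volume \cite[\S14]{Br}, \cite{MYY2}.

For $k=1,2$, a {\it wall of type $k$} is a hyperplane
$$f^\perp\cap\mathcal C_v,\qquad f\in\Lambda,\quad f^2=0,\quad\langle f,v\rangle=k.$$
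These walls are locally finite. We rely on the following known facts.

\begin{itemize}
\item[(a)] $\ms_v(\xi)$ is of finite type and has a proper good moduli space $M_v(\xi)$ \cite{T}, \cite{AHH}, which we take reduced. For $\xi'$ near $\xi$ there are open inclusions $\ms^s_v(\xi)\subset\ms^s_v(\xi')\subset\ms_v(\xi')\subset\ms_v(\xi)$, where $s$ marks the stable locus. For generic $\xi$, the space $M_v(\xi)$ is a Gieseker moduli space of twisted sheaves on a Fourier-Mukai partner \cite{MYY1}. It then carries an ample determinant line bundle.

\item[(b)] For a wall $f^\perp$ of type $1$, the semihomogeneous sheaves of class $\pm f$ define an equivalence with an abelian surface $Y$, taking $f$ to $(0,0,-1)$ and $v$ to $(1,0,-a)$. On the wall, $M_v(\xi)=\widehat Y\times Y^{(a)}$ parametrizes the objects $y\oplus\bigoplus_{i=1}^a\OO_{z_i}[-1]$. On its two sides the stable objects are the $I_Z\otimes y$ and their derived duals \cite{MYY2}, \cite{Y2}.

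\item[(c)] \'Etale locally, $\ms_v(\xi)\to M_v(\xi)$ is the quotient map of the zero fiber $\mu^{-1}(0)$ of the moment map of an Ext quiver \cite[\S5]{Da}. The quotient is normal with symplectic singularities \cite{BS}. If the dimension vector $\alpha$ satisfies $(\beta,\alpha-\beta)\leq-2$ for all $0<\beta<\alpha$, then $\mu^{-1}(0)$ is an integral complete intersection whose general point is simple \cite[Theorems 1.2 and 5.6]{CB}. The form $(\,,)$ is the negative of the Mukai pairing.

\item[(d)] $G$ acts by translating and tensoring, and $\alb(gE)=\alb(E)+\Psi_v(g)$ for an isogeny $\Psi_v$ of degree $a^4$ \cite{Y1}, \cite[\S6.2]{BMOY}. This is a $K$-theoretic identity, valid for all objects. Thus the action map $\Phi_v:K_v(\xi)\times G\to M_v(\xi)$ is \'etale, being the base change of $\Psi_v$. Fourier-Mukai equivalences respect the action and the fibers of $\alb$.
\end{itemize}
By (d), local properties of the moduli spaces and codimensions of $G$-invariant subsets are inherited by $K_v$ and $M_v^\pm$.

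\subsection{The rank of the Mukai form}
A family $\mathcal G$ of complexes over a smooth variety $S$ defines the Mukai form $\Omega_{\mathcal G}$. Up to a constant, it is the component of $\ch_2\mathcal G$ in $H^0(\Omega_S^2)\otimes H^2(\OO_X)$. Its value on tangent vectors with Kodaira-Spencer classes $\alpha,\beta$ is $\tr(\alpha\beta)$. It commutes with pullback and is additive in exact triangles. On $M_v^s(\xi)$ it gives the symplectic form $\Omega_v$.

\begin{lemma}\label{rank}
If the general member of $\mathcal G$ has class $x$ and stable factors of classes $x_i$, then
$$\operatorname{rank}\Omega_{\mathcal G}\leq\sum(x_i^2+2)=x^2-\sum\bigl(\langle x_i,x-x_i\rangle-2\bigr).$$
\end{lemma}
\begin{proof}
After a dominant \'etale base change, the filtration by stable factors exists in the family \cite{BLM}. Then $\Omega_{\mathcal G}$ is the sum of the forms of the factors, and a stable object of class $x_i$ has $x_i^2+2$ independent self-extensions.
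\end{proof}

To apply this bound we need two estimates. Put $g_a(p)=p(2a-p)/2a$.

\begin{lemma}\label{edge}
Let $\xi\in\mathcal C_v$ and $x\in\Lambda\cap\xi^\perp$, with $0<\langle x,v\rangle<2a$.
\begin{itemize}
\item[(i)] If $\xi$ is on no wall of type $1$, then $\langle x,v-x\rangle\geq2$.
\item[(ii)] If $\xi$ is on no wall of type $2$, if $x^2\geq0$, $(v-x)^2\geq0$ and $\langle x,v-x\rangle=2$, then $x=v/2$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $p=\langle x,v\rangle$. Since $\langle v,\xi\rangle^\perp$ is negative definite, $p-x^2=\langle x,v-x\rangle\geq g_a(p)>0$. If this integer is $1$, then $p$ is odd and $g_a(p)\leq1$, so $p=1$ or $2a-1$. Then $x$ or $v-x$ defines a wall of type $1$. In (ii), the Hodge index inequality in $\xi^\perp$ reads $x^2(v-x)^2\leq4$. Neither class is isotropic, so both squares equal $2$ and the classes coincide.
\end{proof}

Call a pair \eqref{pair} {\it ordinary} if $a,b\geq2$ and no isotropic class $0\neq f\in\Lambda$ satisfies both $|\langle f,v\rangle|\leq1$ and $|\langle f,w\rangle|\leq1$. For instance, two nonprimitive vectors form an ordinary pair. Set
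$$u=v+w.$$

\begin{lemma}\label{interior}
Let $x\in\Lambda$ have $Z(x)=p+iq$ with $0<p<2a$ and $0<q<2b$. Then $\langle x,u-x\rangle\geq2$. For an ordinary pair, equality forces $x=u/2$.
\end{lemma}
\begin{proof}
If $x'$ is the projection of $x$ to the negative definite space $\langle v,w\rangle^\perp$, then
$$N:=\langle x,u-x\rangle=g_a(p)+g_b(q)-x'^2,\qquad N\equiv p+q\bmod2.$$
We have $g_a(p)\geq\frac12$, with equality only for $a=p=1$. So $N=1$ would force $p=q=1$, against parity.

Now let the pair be ordinary and $N=2$. Both $g_a(p)$ and $g_b(q)$ are at least $\frac34$. Suppose $p\notin\{1,2a-1\}$. If $a\geq3$, then $g_a(p)\geq\frac43$, which is too large. Hence $a=p=2$. By parity $q$ is even, so likewise $b=q=2$. Then $x'=0$ and $x=u/2$. The same holds if $q\notin\{1,2b-1\}$.

In the remaining case, subtract one of $0,v,w,u$ from $x$ to obtain $f$ with $Z(f)=\pm1\pm i$. Then $f^2=\frac1{2a}+\frac1{2b}+x'^2=2-N=0$, which is excluded.
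\end{proof}

\subsection{The moduli spaces}

\begin{proposition}\label{moduli}
The space $M_v(\xi)$ is irreducible and normal of dimension $v^2+2$, with symplectic, hence rational Gorenstein, singularities and trivial canonical bundle. The fibers of $\alb$ are irreducible. If $\xi$ is on no wall of type $1$, then:
\begin{itemize}
\item[-] the complement of $M^s_v(\xi)$ has codimension at least $2$;
\item[-] $\ms_v(\xi)$ is an integral local complete intersection of dimension $v^2+1$, with trivial dualizing sheaf;
\item[-] the general object does not change as $\xi$ moves without meeting a wall of type $1$.
\end{itemize}
\end{proposition}
\begin{proof}
On a wall of type $1$ use (b). Otherwise Lemma \ref{edge}(i) verifies the hypothesis in (c), so the stable objects are dense in the stack. The same lemma bounds the dimension of the strictly semistable locus by $\sum(x_i^2+2)\leq v^2$. In the quiver model, stabilizers act trivially on the dualizing sheaf of the stack. This sheaf thus descends to $M_v(\xi)$, where the top power of $\Omega_v$ trivializes it.

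By (a) and density, nearby stacks share a dense open substack. We can therefore move $\xi$ next to a wall of type $1$ or, if there is none, to a Gieseker chamber for a generic polarization. There the space and the fibers of $\alb$ are irreducible, by (b) or by \cite{Y1}, \cite[Theorem 4.4]{KLS}, \cite{PR}.
\end{proof}

For Riemann-Roch calculations we use a {\it cover} of $M_v(\xi)$, meaning a smooth projective variety $S$ with a family of semistable objects such that $S\to M_v(\xi)$ is onto. In case (b) take $\widehat Y\times Y^a$. Otherwise, Kirwan's partial desingularization in the form of \cite{ER} replaces the stack birationally by a $\mathbb C^\star$-gerbe over a proper Deligne-Mumford stack. Dominate the latter by a smooth projective variety, and split the gerbe by a Brauer-Severi fibration.

\subsection{The theta bundles}
Fix a pair \eqref{pair} with $w\in\mathcal C_v$. Then $\sigma=\sigma_w$, $M_v=M_v(w)$ and $M_w=M_w(-v)$. For $E\in\mathcal S(0)$ and $F\in\mathcal S(\frac12)$, Serre duality gives $\Ext^i(E,F)=0$ for $i\neq0,1$. Hence the line bundle
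$$\Theta=\det\RHom(\EE,\FF)^{-1}$$
has a canonical section $\theta$, vanishing where $\Hom(E,F)\neq0$. The stable factors of $E$ are orthogonal to $w$, and those of $F$ to $v$. So stabilizers act trivially, and $(\Theta,\theta)$ descends to $M_v\times M_w$.

We write $\Theta_F,\theta_F$ and $\Theta_E,\theta_E$ for the restrictions to the factors. The numerical class of $\Theta_F$ depends linearly on $v(F)$. The construction is invariant under the diagonal action of $G$. By Serre duality it is also symmetric under
$$(v,w;E,F)\mapsto(w,-v;F,E[1]).$$

Note that {\it a nonsplit extension $E\to V\to F$ of stable objects of phases $0$ and $\frac12$ lies in $\mathcal S(0,\frac12)$.} Indeed, a stable quotient of phase $0$ would receive an isomorphism from $E$, and a stable subobject of phase $\frac12$ would map isomorphically to $F$.

\begin{lemma}\label{nonzero}
If $\sigma$ is on no wall of type $1$ for $v$ or for $w$, then $\theta\neq0$.
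\end{lemma}
\begin{proof}
Otherwise $\Ext^1(F,E)=\Ext^1(E,F)^\vee\neq0$ for all stable $E,F$. We obtain a family of nonsplit extensions whose Mukai form $\Omega_v+\Omega_w$ has rank $u^2+4$. By Lemmas \ref{rank} and \ref{interior}, this rank is at most $u^2+2$ if the general extension is stable, and at most $u^2$ if it is not.
\end{proof}

\begin{proposition}\label{ample}
The line bundles $\Theta_F\to M_v$ and $\Theta_E\to M_w$ are ample. In particular they have no higher cohomology.
\end{proposition}
\begin{proof}
By symmetry we only consider $\Theta_F$. It has positive degree on every curve in $M_v$, by the positivity lemma of Bayer and Macr\`i \cite[Lemma 3.3]{BM}. In case (b), $w$ becomes $(0,L,0)$ with $L^2>0$, and $\Theta_F$ is numerically $\widehat L\boxtimes L^{(a)}$. Here $\widehat L$ is the class on $\widehat Y$ dual to $L$. Thus $L$ and $\Theta_F$ are ample.

Otherwise, take a generic $\xi$ near $w$. The morphism $M'=M_v(\xi)\to M_v$ is birational, and $M'$ carries an ample class $\Theta_h$ with $h\in v^\perp$. For $m\gg0$, Lemma \ref{nonzero} applies to $v$ and $w'=2(mw-h)$. So some $\sigma_{w'}$-semistable $F'$ of class $w'$ has $\RHom(E,F')=0$ for general $E\in M'$. All objects of $M'$ have $\sigma_{w'}$-phases close to $0$, so $\theta_{F'}$ is defined on all of $M'$. Thus $\Theta_{w'}$ is effective and $\Theta_w$ is big. By the basepoint-free theorem, $\Theta_F$ is semiample on $M'$, hence on $M_v$. Being positive on curves, it is ample on $M_v$. Kodaira vanishing applies by Proposition \ref{moduli}.
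\end{proof}

Normalize the maps $\alb$ by $E_0\in M_v$ and $F_0\in M_w$, and set $A=\Theta_{F_0}$, $B=\Theta_{E_0}$. As in \cite[Theorem 1]{O}, we have
\begin{equation}\label{seesaw}
\Theta\cong(A\boxtimes B)\otimes(\alb\times\alb)^\star\mathcal N,\qquad
\mathcal N_{(x,y),(x',y')}=\bigl(\mathcal P_{x,y'}\otimes\mathcal P_{x',y}^{-1}\bigr)^{\pm1},
\end{equation}
with $\mathcal P$ the Poincar\'e bundle. Indeed, $\Theta\otimes(A\boxtimes B)^{-1}$ is trivial on both axes, so it is determined by the $H^1\otimes H^1$ component of its Chern class. By Riemann-Roch on covers, this component pairs the parts of $\ch\EE^\vee$ and $\ch\FF$ in $H^1\otimes H^{\rm odd}(X)$. The parts involving $H^1(X)$ and $H^3(X)$ record the variation of $\det E$ and $\det\widehat E$ respectively. Dualizing changes the sign of the first but not of the second, which gives \eqref{seesaw}.

The bundle $\mathcal N$ identifies $G$ with $\widehat G$, and it is {\it trivial on the antidiagonal}. Since $\Theta$ is not a box product, the zero locus of $\theta$ has a component dominating both factors. Along it, $\RHom(E,F)$ has cohomology in both degrees $0$ and $1$. We will use this to rule out shifts when comparing birational models.

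\section{The theta divisor is fibered in curves}\label{curves}

In this section and the next, the pair $(v,w)$ is ordinary. In particular $\sigma$ is on no wall of type $1$ for $v$ or $w$. The same is true for $u$: if $Z(f)=p+iq$ is a positive multiple of $Z(u)$, then $\langle f,u\rangle=p+q\geq2$. The space $M_u=M_u(aw-bv)$ of $\sigma$-semistable objects of class $u$ is projective by Proposition \ref{ample}.

We work in the noetherian heart $\mathcal A=\mathcal S(-\frac14,\frac34]$. Let $\mathfrak T$ be the stack of triples
$$(E,F,e),\qquad E\in\ms_v,\quad F\in\ms_w,\quad e\in\Ext^1(F,E),$$
and let $V_e$ be the extension given by $e$. The open substack where $V_e$ is stable is a $\mathbb C^\star$-gerbe over an algebraic space, which has a morphism $\pi$ to $M_u^s$. This space is open in the relative Quot space of quotients in $\mathcal A$. Hence it is separated \cite[\S11]{BLM}, and the fibers of $\pi$ have tangent spaces $\Hom(E,F)$.

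\begin{proposition}\label{fibration}
There is a $G$-invariant open set $U\subset M_u^s$, with complement of codimension at least $2$ in $M_u$, such that $Q=\pi^{-1}(U)$ has the following properties.
\begin{itemize}
\item[(i)] $\pi:Q\to U$ is proper, and $Q\to M_v\times M_w\times U$ is finite.
\item[(ii)] $Q$ is a local complete intersection of pure dimension $\dim U+1$, and $\omega_{Q/U}\cong\Theta|_Q$. At the general point of each component, $E$ and $F$ are stable.
\item[(iii)] Over a dense $G$-invariant open set $U^\circ\subset U$, the morphism $\pi$ is smooth, $E$ and $F$ are stable, and $\dim\Hom(E,F)=1$. The preimage of $U^\circ$ is a dense open subset of the theta divisor. There, up to a nonzero constant, the isomorphism in (ii) is
$$\Theta=\Hom(E,F)^\vee\otimes\Ext^1(E,F)\longrightarrow\Hom(E,F)^\vee=\omega_{Q/U},$$
induced by $\nu\mapsto\tr(e\nu)$ on $\Ext^1(E,F)$.
\end{itemize}
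\end{proposition}

\subsection{Properness}
Let $\mathfrak G\subset\mathfrak T\times M_u^s$ be the closure of the graph of $\pi$. The Mukai form of $V_e$ equals the pullback of $\Omega_u$ on the graph. The two forms then agree on a resolution of a chart of $\mathfrak G$, and so on every smooth variety mapping to $\mathfrak G$.

Let $\mathfrak B\subset\mathfrak G$ be the locus where $V_e$ lies in $\mathcal S(0,\frac12)$ but is not semistable. Some stable factor of such a $V_e$ has class different from $u/2$. By Lemmas \ref{rank} and \ref{interior}, the Mukai form has rank less than $u^2$ along $\mathfrak B$. But $\Omega_u$ has rank $u^2$ on every divisor of $M_u^s$. Hence the image of $\mathfrak B$ has codimension at least $2$. Let $U$ be the complement of its closure.

We check the valuative criterion by Langton's method, using the extension of $\mathcal A$ over a curve constructed in \cite{AP}. Let $(\Delta,0)$ be a smooth curve germ with uniformizer $z$, and let $\Delta\setminus0\to Q$ be a morphism whose image in $U$ has a limit. After a finite base change, this limit is given by a stable family $\VV$ over $\Delta$, and $E,F$ extend to semistable families $\EE,\FF$. Multiplying $e$ by a power of $z$, we obtain a sequence
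$$0\to\EE\to\VV'\to\FF\to0$$
over $\Delta$, with $\VV'\cong\VV$ away from $0$. The special fiber $V'_0$ lies in $\mathcal S[0,\frac12]$. We remove the two extreme phases in turn.

First choose an inclusion $\VV\subset\VV'$. Suppose $V'_0$ has a quotient $0\neq P\in\mathcal S(0)$. The map $E_0\to P$ is onto, since its cokernel has phase $0$ and is a quotient of the special fiber of $\FF$. (In this proof, subscripts $0$ denote special fibers.) Replace $\EE$ and $\VV'$ by the kernels of their maps to $P$. The new $\EE$ is again a semistable family. As $\Hom(V_0,P)=0$, we still have $\VV\subset\VV'$. The nonnegative integer $(\operatorname{Re}Z+\operatorname{Im}Z)(\VV'/\VV)$ has dropped. After finitely many steps, $V'_0\in\mathcal S(0,\frac12]$.

Next choose an inclusion $\VV'\subset\VV$. A subobject $0\neq P\in\mathcal S(\frac12)$ of $V_0'$ injects into $F_0$. Replace $\VV'$ and $\FF$ by $z^{-1}$ times the preimages of $P$. The new $\FF$ is a semistable family. The new special fiber of $\VV'$ is built from $P$ and $V'_0/P$, so it still has no quotient of phase $0$. As $\Hom(P,V_0)=0$, we still have $\VV'\subset\VV$, and the process stops for the same reason.

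Now $V'_0\in\mathcal S(0,\frac12)$, and we have a point of $\mathfrak G$ over $V_0\in U$. It is not in $\mathfrak B$, so $V'_0$ is semistable. Since $M_u$ is separated, $V'_0\cong V_0$. This is the required limit in $Q$.

\subsection{Finiteness}
Let $\Gamma$ be a smooth projective curve mapping to a fiber of $\pi$, with family $\EE\to V\boxtimes\OO_\Gamma\to\FF$. Suppose its images in $M_v$ and $M_w$ are points. For a line bundle $L$ on $\Gamma$, put $\EE_L=\RG(\Gamma,\EE\otimes L)$, a complex on $X$.

For suitable $L$ of large degree, $\EE_L\in\mathcal S(-1,0]$; see \cite{AP} and the proof of \cite[Lemma 3.3]{BM}. Moreover $\operatorname{Im}Z(\EE_L)=-\deg_\Gamma\Theta_w=0$, so $\EE_L\in\mathcal S(0)$. Twisting $L$ by a point changes $\EE_L$ by a cone with a fiber of $\EE$. The objects with integral phases form a triangulated subcategory, so $\EE_L$ has integral phases for {\it every} $L$. Likewise $\FF_L$ has phases in $\frac12+\mathbb Z$.

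If $L$ is acyclic, then $\FF_L\cong\EE_L[1]$, so both vanish. Now fix $L$ of degree $g(\Gamma)$ with $h^0(L)=1$. For general $c\in\Gamma$ the bundle $L(-c)$ is acyclic. Restriction to $c$ therefore identifies the fixed morphism $\EE_L\to V$ with $E_c\to V$. So $\Gamma\to Q$ is constant, which completes (i).

\subsection{The dualizing sheaf}
Locally on $\ms_v\times\ms_w$, represent $\RHom(\EE,\FF)$ by a map $K^0\to K^1$ of bundles of equal rank. Then $\mathfrak T$ is cut out in the total space of $(K^1)^\vee$ by a section of $(K^0)^\vee$. By Proposition \ref{moduli}, every component of $Q$ has dimension at least $u^2+3$.

Conversely, after a generically finite base change of a component, the stable factors of $E$ and $F$ define a map to
$$\prod M^s_{v_i}\times\prod M^s_{w_j}\times U.$$
It is generically finite by (i). Its image is isotropic for the symplectic form $\sum\Omega_{v_i}+\sum\Omega_{w_j}-\Omega_u$. By Lemma \ref{edge}(i), the target has dimension at most $2u^2+6$, with equality only if $E$ and $F$ are stable.

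So $Q$ has the expected dimension, and $E,F$ are generically stable. The dualizing sheaves of $\ms_v$, $\ms_w$ and $U$ are trivial, and adjunction gives
$$\omega_{Q/U}\cong\det K^1\otimes(\det K^0)^{-1}=\Theta.$$
This proves (ii).

\subsection{The general fiber}
Consider a family of semistable pairs $(E,F)$ in the theta divisor on which $\Omega_\EE+\Omega_\FF$ has rank greater than $u^2$. We claim that at its general point $E$, $F$ and a general extension $V_e$ are stable.

Choose stable factors with $\Ext^1(F_j,E_i)\neq0$. Let $V'$ be the direct sum of a general extension of $F_j$ by $E_i$ with all the remaining factors. After a base change the $V'$ form a family, with the same Mukai form. Suppose $V'$ is not stable. The central charges of its stable factors lie in the rectangle $[0,2a]\times[0,2b]$. None is a corner, because the extension lies in $\mathcal S(0,\frac12)$ and the other summands are proper factors of $E$ or $F$. Each factor $x$ thus has $\langle x,u-x\rangle\geq2$: in the interior by Lemma \ref{interior}, and on the edges by Lemma \ref{edge}(i) applied to $x$ or $u-x$. This contradicts Lemma \ref{rank}, and the claim follows.

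Let $T\subset Q$ be an irreducible subvariety dominating $U$. By the claim, $E$ and $F$ are stable at its general point. Let $T'$ be a dense open part of its image in $M_v^s\times M_w^s$ on which $k=\dim\Hom(E,F)$ is constant. The preimage of $T'$ in $Q$ is open in a $\mathbb P^{k-1}$-bundle and dominates $U$. On it, $\pi^\star\Omega_u$ is pulled back from $T'$. Since $\Omega_u$ is nondegenerate, $\pi$ contracts the fibers over $T'$. Finiteness gives $k=1$.

Thus the closed locus where $k\geq2$, or where $E$ or $F$ is strictly semistable, does not dominate $U$. Let $U^\circ$ be the complement of its image. Over $U^\circ$ the fibers have one dimensional tangent spaces, so $\pi$ is smooth by (ii). Also $\pi^{-1}(U^\circ)$ is open in the theta divisor. On each component of this divisor, $\Omega=\Omega_v+\Omega_w$ has rank $u^2+2$. By the claim, each component maps rationally to $M_u^s$, and the rank shows that it dominates. So $\pi^{-1}(U^\circ)$ is dense.

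Finally, trivialize $\Theta$ at a point of $\pi^{-1}(U^\circ)$ by $e$ and a generator $\phi\in\Hom(E,F)$. Then
$$d\theta(\alpha,\beta)=\pm\tr\bigl(e(\beta\phi-\phi\alpha)\bigr),$$
so the Hamiltonian vector of $\theta$ is $(\pm e\phi,\pm\phi e)$. It is tangent to the fiber of $\pi$, since $\Omega$ restricts to $\pi^\star\Omega_u$. Comparing Kodaira-Spencer classes, it is the tangent vector $\pm\phi$. The adjunction isomorphism is here the residue of $\Omega^{m+1}/\theta$, where $2m=\dim U$. The contraction of this residue with the Hamiltonian vector is $\pm(m+1)\pi^\star\Omega_u^m$. This proves (iii). \qed

\section{Inverting the duality map}\label{inverse}

Recall that $A=\Theta_{F_0}$, $B=\Theta_{E_0}$, and that $K_v$, $K_w$ are the fibers of $\alb$ through the reference objects. By \eqref{seesaw}, $\theta_E\in A|_E\otimes H^0(M_w,B)$ for $E\in K_v$.

\begin{proposition}\label{reproduce}
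Let $(v,w)$ be ordinary, fix $E_0$, and take $F_0$ in a general fiber of $\alb$. There is a bilinear pairing
$$[\,,]:H^0(M_v,A)\times H^0(M_w,B)\to\mathbb C$$
such that $[s,\theta_E]=s(E)$ for all $s$ and all $E\in K_v$. In particular, $s|_{K_v}$ lies in the image of $\D^\vee:H^0(M_w,B)^\vee\to H^0(K_v,\Theta_w)$.
\end{proposition}

The pairing is built from the conjugates of the three symplectic forms.

\begin{lemma}\label{classes}
There are classes $\epsilon_x\in H^2(M_x,\OO)$, for $x=u,v,w$, with the following properties.
\begin{itemize}
\item[(i)] $\epsilon_v+\epsilon_w=\pi^\star\epsilon_u$ in $H^2(Q,\OO)$.
\item[(ii)] Let $E\in M_v^s$, and let $\gamma\in\Ext^2(E,E)$ have trace $1$. The action of $\gamma$ on the complex $\RHom(E,\FF)$ over $\ms_w$ has trace $\epsilon_w\in H^2(\ms_w,\OO)=H^2(M_w,\OO)$.
\end{itemize}
\end{lemma}
\begin{proof}
As $M_x$ has rational singularities, $H^2(M_x,\mathbb C)$ is a pure Hodge substructure of the cohomology of a resolution, with the same $(2,0)$ part \cite[Lemma 2.1]{BL}. The form $\Omega_x$ extends to the resolution, so it defines a class in $H^2(M_x,\mathbb C)$. Let $\epsilon_x$ be the image of its conjugate in $H^2(M_x,\OO)$.

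Let $\overline Q$ be the scheme-theoretic image of $Q$ in $M_v\times M_w\times M_u$. The form $\Omega_v+\Omega_w-\Omega_u$ vanishes generically on each reduced component. Its class thus vanishes on a resolution, so it lies in $W_1H^2(\overline Q,\mathbb C)$ \cite[8.2.5]{De}. The class comes from a pure structure of weight $2$, so it is zero by strictness. Conjugating and mapping to $H^2(\overline Q,\OO)$ gives (i).

For (ii), take covers $S'\to M_v$ and $S\to M_w$. Consider the component of $\ch_2\RHom(\EE,\FF)$ in $H^{2,0}(S')\otimes H^{0,2}(S)$. For reasons of Hodge type, Riemann-Roch involves only the part of $\ch\EE^\vee$ in $H^{2,0}(S')\otimes H^{0,2}(X)$ and the part of $\ch\FF$ in $H^{0,2}(S)\otimes H^{2,0}(X)$. So the component is a nonzero multiple of $\Omega_\EE\otimes\overline{\Omega_\FF}$.

Now compute $\ch_2$ from the Atiyah class. On tangent vectors to $S'$ at a stable $E$, with Kodaira-Spencer classes $\alpha,\beta$, we get a constant multiple of the trace of $\alpha\beta=\Omega_\EE(\alpha,\beta)\gamma$ acting on $\RHom(E,\FF)$. Since $H^2(M_w,\OO)$ injects into $H^2(S,\OO)$, statement (ii) holds for general $E$ after a common rescaling of the three classes. By continuity it holds for all stable $E$.
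\end{proof}

\subsection{Construction of the pairing}
Normalize $\alb$ on $M_u$ by $E_0\oplus F_0$, and put
$$U_0=U\cap K_u,\qquad Q_0=\pi^{-1}(U_0).$$
The variety $K_u$ is normal, irreducible and projective, and $K_u\setminus U_0$ has codimension at least $2$. Hence $H^0(U_0,\OO)=\mathbb C$. On $Q_0$ we have $\alb(E)+\alb(F)=0$. By \eqref{seesaw}, Proposition \ref{fibration} and $G$-equivariance,
$$\omega_{Q_0/U_0}\cong A\boxtimes B.$$
Since $\pi$ is proper, Grothendieck duality provides a trace map
$$R^1\pi_\star(A\boxtimes B)\to\OO_{U_0}.$$
Over $U^\circ$ it is the usual trace on the fibers.

Represent the $\epsilon_x$ by \v Cech cocycles on affine covers, and pull them back to a common refinement. By Proposition \ref{ample}, for sections $s$ of $A$ and $t$ of $B$ we can choose $1$-cochains $s'$ on $M_v$ and $t'$ on $M_w$, linearly in $s$ and $t$, with
$$\delta s'=\epsilon_v s,\qquad\delta t'=\epsilon_w t.$$
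By Lemma \ref{classes}(i), fix $h$ on $Q_0$ with $\delta h=\epsilon_v+\epsilon_w-\pi^\star\epsilon_u$. Over an affine open subset of $U_0$ write $\epsilon_u=\delta h'$; the cochain $h'$ is unique up to a coboundary. Then
\begin{equation}\label{cocycle}
s't+st'-(h+\pi^\star h')\,st
\end{equation}
is a $1$-cocycle with values in $A\boxtimes B$, and its class does not depend on $h'$. The traces of these classes glue to a regular function on $U_0$. We define $[s,t]$ to be its constant value.

\subsection{Choice of a fiber}
The map $(E,F)\mapsto(E,\alb(F))$ sends the theta divisor onto $M_v\times G$, because $\Theta_E$ is ample and the fibers of $\alb$ on $M_w$ have dimension $2b-2>0$. The image of $\pi^{-1}(U^\circ)$ is dense and $G$-invariant, so it contains a dense open subset of $K_v\times G$.

Consequently, for $F_0$ in a general fiber and $E\in K_v$ general, there is $F\in K_w$ with
$$c_0=(E,F)\in\pi^{-1}(U^\circ).$$
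We may also assume $t=\theta_E\neq0$, by Lemma \ref{nonzero}. It suffices to prove the formula for such $E$.

Let $V=\pi(c_0)\in U_0$, and let $C=\pi^{-1}(V)$. This is a smooth projective curve, possibly disconnected. For $c\in C$ consider the composition
$$\phi_c:E\to V\to F_c.$$
It vanishes only at $c_0$. The zero is simple, since the derivative is the isomorphism $T_{c_0}C\cong\Hom(E,F)$. In particular {\it $t$ vanishes identically on $C$}. So \eqref{cocycle} restricts to $st'$, and $[s,t]$ is the trace of the product of $s$ with the class
$$t'|_C\in H^1(C,B).$$

\subsection{The residue calculation}
Let $\mathcal B=[\OO\xrightarrow{\,t\,}B]$, in degrees $0$ and $1$. By Proposition \ref{ample}, $\epsilon_w$ has a unique lift to $\mathbb H^2(M_w,\mathcal B)=\mathbb H^2(\ms_w,\mathcal B)$. It is represented by $(\epsilon_w,\pm t')$. We describe this lift in a second way. All signs below are universal.

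The stack $\ms_w$ is integral and $t\neq0$. Hence $\KK=\RHom(E,\FF)$ is a shifted sheaf, annihilated by $t$. The trace $\REnd\,\KK\to\OO$ therefore lifts to
$$\tau:\REnd\,\KK\to\mathcal B.$$
The lift is unique, also locally, because $\Ext^{-1}(\KK,\KK\otimes B)=0$. In a local presentation $d:K^0\to K^1$ of $\KK$, it is thus given by the supertrace in degree $0$, and by
$$\psi\mapsto\tr(\adj(d)\psi),\qquad\psi:K^0\to K^1,$$
in degree $1$. By Lemma \ref{classes}(ii), the lift of $\epsilon_w$ is $\tau(\gamma)$.

Restrict to $C$, where $\mathcal B=\OO\oplus B[-1]$. Let $\HH^0,\HH^1$ be the cohomology sheaves of $\KK_C$. The adjugate induces a map
$$\rho:\HH^1\to\HH^0\otimes B.$$
On components of $C$ where $\HH^0$ has rank at least $2$, the adjugate vanishes, and so does the class $t'|_C$. Discard these components; they do not contain $c_0$. On the others, $\phi$ identifies $\HH^0$ with $\OO(c_0)$. Let $\widetilde\phi$ be the corresponding generator of $\HH^0(-c_0)$. The second component of $\tau$ is then
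$$\REnd\,\KK_C\xrightarrow{\ \widetilde\phi\ }\KK_C(-c_0)\longrightarrow\HH^1(-c_0)[-1]\xrightarrow{\ \rho\ }B[-1].$$
This can be checked locally, as the source lies in degrees $\leq1$. So $t'|_C$ is, up to sign, the image of
$$\widetilde\phi\gamma\in\mathbb H^2(C,\KK_C(-c_0))=\Ext^2\bigl(E,\RG(C,\FF(-c_0))\bigr).$$

The universal quotient gives a morphism of triangles on $X$:
$$\begin{CD}
E@>>>V@>>>F@>e>>E[1]\\
@V\widetilde\phi VV@VVV@|@VV\widetilde\phi V\\
\RG(C,\FF(-c_0))@>>>\RG(C,\FF)@>>>F@>\partial>>\RG(C,\FF(-c_0))[1].
\end{CD}$$
By Serre duality, $\gamma=e\nu$ for the element $\nu\in\Ext^1(E,F)$ with $\tr(e\nu)=1$. Hence $\widetilde\phi\gamma=\partial\nu$. It follows that $t'|_C$ is, up to sign, the coboundary of the polar part
$$\rho(\nu)\in B(c_0)|_{c_0}=\Theta|_{c_0}\otimes T_{c_0}C.$$

At $c_0$, the map $\rho$ is the tautological isomorphism $\Ext^1(E,F)\cong\Theta\otimes\Hom(E,F)$. By Proposition \ref{fibration}(iii), the isomorphism $\Theta|_C\cong\omega_C$ takes $\rho(\nu)$ to a nonzero constant. The identifications of $\Theta$ with $A\boxtimes B$ on $Q_0$ and on $K_v\times M_w$ both come from \eqref{seesaw}, and they agree at $c_0\in K_v\times K_w$. Thus $st'|_C$ is the coboundary of a simple pole with residue $\lambda s(E)$, where $\lambda\neq0$ is independent of $s$ and $E$. Dividing the pairing by $\lambda$ proves Proposition \ref{reproduce}. \qed

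\section{The Verlinde bundles and the duality}\label{bundles}

\subsection{Verlinde bundles}
Let $(v,w)$ be any pair \eqref{pair}, and put $\mathbb E_v=\alb_\star A$ and $\mathbb E_w=\alb_\star B$. The restriction of $\Phi_v^\star A$ to $K_v\times\{g\}$ is $\Theta_{g^{-1}F_0}$, which is independent of $g$ by \eqref{seesaw}. Hence $\Phi_v^\star A=\Theta_w\boxtimes\mathcal L$ for an ample $\mathcal L$ on $G$, and
$$\Psi_v^\star\mathbb E_v=H^0(K_v,\Theta_w)\otimes\mathcal L.$$
Again by \eqref{seesaw},
$$t_g^\star\mathcal L\otimes\mathcal L^{-1}=\Psi_v^\star\bigl(\mathcal N|_{G\times\{-\Psi_w(g)\}}\bigr),$$
so $\chi(\mathcal L)^2=\deg\Psi_v\deg\Psi_w=a^4b^4$. Thus $\mathbb E_v$ is locally free, its twists by $\operatorname{Pic}^0(G)$ have no higher cohomology, and
\begin{equation}\label{ratio}
h^0(M_v,\Theta_w)=\frac{b^2}{a^2}\,h^0(K_v,\Theta_w).
\end{equation}
Such a bundle is continuously globally generated \cite[Proposition 2.13]{PP}. In our terms:
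\begin{itemize}
\item[$(\ast)$] as $\alb(F)$ varies in any dense open subset of $G$, the images of the restriction maps $H^0(M_v,\Theta_F)\to H^0(K_v,\Theta_w)$ span the target.
\end{itemize}

\begin{lemma}\label{three}
If $\D$ is an isomorphism for $(v,w)$, then so are $\D^+$, $\D^-$, and the map $\D$ for $(w,-v)$.
\end{lemma}
\begin{proof}
The section $\theta$ defines a morphism of vector bundles
$$\mathbb E_v^\vee\to\widehat{\mathbb E}_w:=\mathbf Rp_{1\star}(p_2^\star\mathbb E_w\otimes\mathcal N).$$
Its fiber at $0$ is $\D$. By $G$-invariance it is an isomorphism on every fiber.

Let $G'\subset G$ be an abelian subvariety of dimension $k$, and let $G''$ be the kernel of the map $G\to\widehat{G'}$ defined by $\mathcal N$. Apply $H^k(G',\cdot)$ to
$$\mathbb E_v^\vee|_{G'}\xrightarrow{\ \sim\ }\widehat{\mathbb E}_w|_{G'}\longrightarrow\OO_{G'}\otimes H^0(G'',\mathbb E_w).$$
The second arrow becomes an isomorphism, because $\mathbf Rp_{2\star}(\mathcal N|_{G'\times G})=\OO_{G''}[-k]$. By Serre duality, the composition is the map
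$$H^0(\alb^{-1}G',A)^\vee\to H^0(\alb^{-1}G'',B)$$
defined by $\theta$. For $G'=X\times0$ or $0\times\widehat X$ we have $G''=G'$, and we obtain $\D^\pm$. For $G'=G$ we obtain the transpose of $\D$ for $(w,-v)$.
\end{proof}

\subsection{Proof of Theorem \ref{main} for ordinary pairs}
By Proposition \ref{reproduce} and $(\ast)$, the map $\D^\vee$ is surjective. The same holds for $(w,-v)$. Together with \eqref{ratio}, this gives
$$h^0(K_v,\Theta_w)\leq h^0(M_w,\Theta_v)=\frac{a^2}{b^2}h^0(K_w,\Theta_v)\leq\frac{a^2}{b^2}h^0(M_v,\Theta_w)=h^0(K_v,\Theta_w).$$
So $\D$ is an isomorphism, and Lemma \ref{three} applies. \qed

\subsection{Proof of Theorem \ref{verlinde}}
By \eqref{ratio} and Kodaira vanishing, it suffices to show that
\begin{equation}\label{chi}
\chi(K_v,\Theta_w)=a\binom{a+b-1}{a-1}.
\end{equation}
Since the singularities are rational, we may replace $K_v$ by $K_v(\xi)$ for a generic $\xi$ near $w$. If $a=1$, then $K_v$ is a point. If $v$ is primitive and $a\geq3$, then $K_v(\xi)$ is of generalized Kummer type and $\Theta_w$ has Beauville-Bogomolov square $w^2$ \cite{Y2}. In that case \eqref{chi} is known; see \cite[Proposition 1]{MO1} and \cite[\S6.1]{BMOY}.

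Now let $v$ be arbitrary, with $a\geq2$. On $K_v(\xi)$, both sides of \eqref{chi} are polynomial functions of $w\in v^\perp$. We compare them at primitive vectors $w'$ of large norm in a small open cone around $\xi$. These are Zariski dense in $v^\perp$.

The pairs $(v,w')$ are ordinary. Indeed, an isotropic class $f$ with $|\langle f,v\rangle|,|\langle f,w'\rangle|\leq1$ has bounded projection to the positive plane spanned by $v,w'$. So it belongs to a fixed finite set. For generic $\xi$, each nonzero $f$ in this set has $|\langle f,w'\rangle|\to\infty$.

The duality for ordinary pairs now gives
$$\chi(K_v(\xi),\Theta_{w'})=h^0(M_{w'},\Theta_v)=\frac{a^2}{d_{w'}^2}\,\chi(K_{w'},\Theta_v).$$
The known case of \eqref{chi} for $K_{w'}$ yields \eqref{chi} for $(v,w')$. The two polynomials therefore agree. \qed

\subsection{Proof of Theorem \ref{main} for the remaining pairs}
The source and target of $\D$ now have the same positive dimension. By Lemma \ref{three} we need only treat $\D$, and we may exchange the two vectors. A pair that is not ordinary falls under one of three cases.

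\vskip.05in
{\it Case 1: $w$ is on a wall of type $1$ for $v$.} By (b) and the proof of Proposition \ref{ample}, we may assume $v=(1,0,-a)$ and $w=(0,L,0)$ with $L$ ample. Then $K_v$ parametrizes the objects $\OO\oplus\bigoplus\OO_{z_i}[-1]$ with $\sum z_i=0$.

We claim that a general curve $\{s=0\}$ of class $L$ is the support of a sheaf $F\in M_w$ with $H^\star(F)=0$. The ray $-(1,0,-t)$, $t\geq a$, in $\mathcal C_w$ joins $\sigma$ to Gieseker stability. A wall of type $1$ meeting it is given by $(r,\ell,rt)$ with $\ell\cdot L=1$ and $\ell^2=2r^2t$. The Hodge index theorem forces $r=\ell^2=0$, so $\ell$ is an elliptic curve of degree one.
\begin{itemize}
\item[-] If there is no such curve, the general object of $M_w$ is a general line bundle of Euler characteristic zero on a general curve of class $L$, and this curve is smooth.
\item[-] If there is one, then $(X,L)$ is a product, and a general curve of class $L$ is a union of elliptic curves. Take for $F$ the sum of general degree zero line bundles on them. The summands are semihomogeneous, hence stable, of the same phase.
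\end{itemize}
This proves the claim.

For such $F$, the section $\theta_F$ on $K_v$ is a nonzero multiple of $s(z_1)\cdots s(z_a)$. As $s$ varies in $H^0(\det F)$, these products span $\operatorname{Sym}^aH^0(\det F)=H^0(X^{(a)},\Theta_F)$. So the image of $\D^\vee$ contains the restriction of $H^0(M_v,\Theta_F)$ for general $\alb(F)$. By $(\ast)$, $\D^\vee$ is onto.

\vskip.05in
From now on $\sigma$ is on no wall of type $1$ for either vector. Thus $\theta\neq0$ by Lemma \ref{nonzero}.

\vskip.05in
{\it Case 2: $a=1$.} Then $\D$ is a nonzero map between one dimensional spaces.

\vskip.05in
{\it Case 3: some isotropic $f$ has $\langle f,v\rangle=1$ and $\langle f,w\rangle=\pm1$.} The hyperbolic distance from $w$ to a wall $f'^\perp$ of type $1$ is an increasing function of the positive integer $|\langle f',w\rangle|$. So no such wall is closer to $w$ than $f^\perp$. The same holds with the vectors exchanged. Apply the equivalence of (b) defined by $f$. Up to shifts and twists, the general $E$ and $F$ become ideal sheaves or their derived duals.

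Using Serre duality if necessary, $\RHom(E,F)$ is then a shift of
$$\RG(J_Z\otimes J_W\otimes L\otimes y),\qquad J_Z\in\{I_Z,I_Z^\vee\},\quad J_W\in\{I_W,I_W^\vee\}.$$
Here $Z,W$ are disjoint of lengths $a,b$, and $L$ is ample with $\chi(L)=a+b$. If $J_Z=I_Z^\vee$, then $\mathbb H^0=\mathbb H^0(J_W\otimes L\otimes y)\neq0$, contradicting $\theta\neq0$. So $J_Z=I_Z$, and likewise $J_W=I_W$. There is no shift, by the observation following \eqref{seesaw}.

Hence, on a product of dense open sets, $\theta$ is the rank one theta section of \cite[Theorem 1]{BMOY}. That theorem states that this section induces an isomorphism between spaces of the dimension given in Theorem \ref{verlinde}. The rank of a duality map can be read off on any product of dense open sets, so $\D$ has full rank. \qed

\section{Gieseker semistable sheaves}\label{sheaves}

We first determine when a change of stability preserves the spaces of sections.

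\begin{proposition}\label{compare}
Let $\xi\in\mathcal C_v$. Suppose the segment $[\xi,w]$ meets no wall of type $1$, and $[\xi,w)$ meets no wall of type $2$. Then $M_v(\xi)$ and $M_v$ have the same general object. The resulting birational map identifies the sections of $\Theta_F$ over $M^s_v(\xi)$ and over $M_v$. The same holds for $K_v$ and $M_v^\pm$.
\end{proposition}
\begin{proof}
The first statement is in Proposition \ref{moduli}. Let $\xi_0\in[\xi,w)$ and let $\xi'$ be near $\xi_0$. Suppose $M_v^s(\xi')\setminus M_v^s(\xi_0)$ contains a divisor. The Mukai form has rank $v^2$ on it. By Lemmas \ref{rank} and \ref{edge}, its general member is an extension of two $\sigma_{\xi_0}$-stable objects of class $v/2$. Such an extension is not $\sigma_{\xi'}$-stable. So the complement has codimension at least $2$, and the space of sections is constant along $[\xi,w)$.

For $\xi'$ near $w$, the morphism $M_v(\xi')\to M_v$ is proper and birational between normal spaces, so it preserves sections. The subspaces are handled in the same way, using (d).
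\end{proof}

\subsection{Proof of Theorem \ref{gieseker}}
Dualizing identifies $\mathsf M_v$ with a space $M_{v^\vee}(\xi)$, and it preserves the types of walls. The theta bundles descend to the Gieseker spaces, because $H$ is generic or the first Chern classes are multiples of $H$ \cite[\S8.1]{HL}.

Suppose that the hypothesis of Proposition \ref{compare} holds for both Gieseker spaces, relative to the pair $(v^\vee,\pm w)$. Then their spaces of sections are those of Theorem \ref{main}, and their general objects agree with those of Theorem \ref{main} up to shift. Outside codimension $2$, the complex $\RG(E\otimes^{\mathbf L}F)$ lies in degrees $0$ and $1$, since $c_1(v\cdot w)\cdot H>0$. By the observation following \eqref{seesaw}, there is no relative shift. So the theta sections agree, and the theorem follows from Theorem \ref{main}.

It remains to check the hypothesis. In case (ii) there are no walls of type $1$ or $2$ at all. For case (i) we use a variant of the calculation in \cite[Lemma 5]{BMOY}. By symmetry we only treat $v$.

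Put $H^2=2n$ and $k=-\chi$. The stability condition with central charge $\langle e^{itH},\cdot\rangle$ corresponds to a multiple of $w_t^\vee\in v^\perp$, where
$$w_t=(r_t,d_tH,-k_t)=\bigl(2nd,\ (rnt^2+k)H,\ -2n^2dt^2\bigr).$$
Large $t$ gives Gieseker stability, and $w$ is a positive multiple of some $w_{t_0}$. Note that $2nd\,d_t=rk_t+kr_t$.

Let $f=(p,\eta,q)$ be isotropic and orthogonal to $w_t^\vee$. Put $y=\eta\cdot H$ and $m=\langle f,v\rangle$. Then
$$d_ty=pk_t-qr_t,\qquad m=dy+pk-qr,\qquad y^2\geq4npq,$$
the inequality being the Hodge index theorem. Up to the sign of $f$ there are two possibilities.

\begin{itemize}
\item[-] Suppose $p,q>0$, so $y\neq0$. If $y>0$, then $y<pk_t/d_t<2ndp/r$. Hence $dy\geq4ndpq/y>2qr$, and $m>pk+qr$. If $y<0$, then similarly $|y|<2ndq/k$ and $d|y|>2pk$, so $m<-pk-qr$. In both cases $|m|>2$.
\item[-] Suppose $p\geq0\geq q$. If $p=q=0$, then $m=0$. Otherwise $y>0$ and $m\geq2$. Since $r\geq2$, equality forces $d=y=p=k=1$ and $q=0$. Then $\eta$ is an elliptic curve of degree one, $(d,\chi)=(1,-1)$, and the wall is at $k_t=d_t$.
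\end{itemize}
So the segment meets no wall of type $1$. In the last situation, the ratio $k_t/d_t$ is strictly increasing in $t$, and at $t_0$ it equals $-\chi'/d'\geq1$. Hence no wall of type $2$ is met for $t>t_0$. \qed

\end{document}
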